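# Inductive systems for the symmetric groups and the finite Hecke algebras

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper classifies the inductive systems of simple modules for the symmetric groups in characteristic $p$, and for the Hecke algebras $H_n(q)$ at a complex root of unity. This determines the primitive ideals of $\mathbb FS_\infty$ and $H_\infty(q)$.

In Section 3 tilting characters of $GL_N$ are evaluated on unions of geometric progressions, where they become tilting characters of smaller groups. In Sections 4 and 5 this is used to classify the cells of tilting modules for $GL_N$ in every characteristic, and to compute them from the crystal. In Section 6 these results are applied to inductive systems, and a conjecture of Coulembier is proved.

## 1. Introduction

Berg's thesis [Be] follows the simple modules of $H_n(q)$ along the crystal $B(\Lambda_0)$, and builds Carter partitions by adding rim hooks to cores. As it recalls, the crystal records the socle of a restricted simple module, while the full branching rule is unknown. Our aim is to classify the infinite families of simple modules which are closed under the full branching rule.

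### 1.1. Background

We treat two cases together.

- **(S)** $\mathbb F$ is algebraically closed of characteristic $p>0$, $H_n=\mathbb FS_n$, and $\ell=p$.
- **(H)** $\mathbb F=\mathbb C$ and $H_n=H_n(q)$, where $q$ is a primitive $\ell$th root of unity and $\ell\ge2$.

"Regular" means $\ell$-regular. For a regular partition $\mu$ put $P_\mu=\sum_\lambda[S^\lambda:D^\mu]s_\lambda$, where $s_\lambda$ is a Schur function. Write $\lambda\le\mu$ if $D^\lambda$ is a composition factor of the restriction of $D^\mu$ to $H_{|\lambda|}$. Dominance is written $\trianglelefteq$. A nonempty ordered set is *directed* if any two of its elements have an upper bound in it.

**Definition 1.1.1.** An *inductive system* is a nonempty down-set $\Phi$ for $\le$ with no maximal element. It is *proper* if it omits some regular partition, and *indecomposable* if it is not a union of two smaller inductive systems. It is *T-indecomposable* if for all $\lambda,\nu\in\Phi$ there is $\mu\in\Phi$ of size $|\lambda|+|\nu|$ such that $D^\lambda\boxtimes D^\nu$ is a composition factor of the restriction of $D^\mu$.

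Zalesskii [Za] introduced inductive systems to study ideals of algebras such as $H_\infty=\bigcup H_n$. The ideals of $\mathbb CS_\infty$ were described by Formanek and Lawrence [FL]. Baranov and Kleshchev [BaK] found the minimal inductive systems for $p>2$, and Coulembier [C2] recently found them for $p=2$ and in case (H).

Coulembier conjectured [C1, Conjecture 5.1.2] that the T-indecomposable systems correspond to the semisimple objects of the category $\mathrm{Ver}_{p^\infty}$ of [BEO]. He confirmed the prediction for systems whose partitions have at most three parts [C2].

### 1.2. Results of this paper

**Definition 1.2.1.** In case (S) a *word* is a sequence $\mathbf k=(k_1,k_2,\dots)$ of integers between $1$ and $p$, almost all equal to $1$. In case (H) it is a one-term sequence $(k_1)$ with $1\le k_1\le\ell$. Its *rank* is $\prod_r k_r$. A *label* is a finite multiset $X$ of words, and its rank is the sum of their ranks. It is *regular* if each of its words has $k_1<\ell$.

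Put $\Sigma_k(\eta)=(\eta^{k-1},\eta^{k-3},\dots,\eta^{1-k})$. Let $x(\mathbf k)$ be the list of all products $\prod_r\eta_r$ with $\eta_r\in\Sigma_{k_r}(e^{\pi i/\ell^r})$. Concatenating these lists over the words of a label $X$ of rank $N$ gives a point $x(X)\in\mathbb C^N$.

Let $X$ be a regular label of rank $N\ge1$ and let $\nu$ be a regular partition. Define $\Phi(X,\nu)$ to be the down-set generated by the partitions
$$(\alpha_1,\dots,\alpha_N,\nu_1,\nu_2,\dots),\qquad \alpha\text{ regular},\quad \alpha_N>\nu_1,\quad P_\alpha(x(X))\ne0 .$$

**Theorem 1.2.2.**

1. The map $(X,\nu)\mapsto\Phi(X,\nu)$ is a bijection onto the set of proper indecomposable inductive systems.
2. Every inductive system is uniquely an irredundant finite union of indecomposable ones, and descending chains of inductive systems terminate.
3. The algebra $H_\infty$ has a smallest primitive ideal, and the other primitive ideals are in bijection with the pairs $(X,\nu)$.

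**Theorem 1.2.3.** The proper T-indecomposable systems are exactly the systems $\Phi(X,\emptyset)=\{\lambda:P_\lambda(x(X))\neq0\}$. In case (S) they correspond bijectively to the nonzero semisimple objects of $\mathrm{Ver}_{p^\infty}$, as conjectured in [C1].

**Example 1.2.4.** Let $p>2$, and let $X$ consist of the word with $k_r=2$ and all other entries $1$. Then $\Phi(X,\emptyset)$ is the set of partitions $(\lambda_1,\lambda_2)$ with $\lambda_1-\lambda_2<p^r-1$.

Both theorems rest on a recursion for the cells of tilting modules for $GL_N$ (Theorem 4.1.2). Andersen [An] studied these cells, and Ostrik [Os] found them for quantum groups with $\ell$ large. Achar, Hardesty and Riche [AHR] conjectured a recursion of this shape for reductive groups in large characteristic. We prove it for $GL_N$ with no restriction on $p$.

Section 2 reviews tilting characters, and Section 3 contains the main computation. Section 4 classifies cells and prime tensor ideals. Section 5 finds the cell of a weight using crystal operators. Section 6 proves the two theorems above.

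## 2. Definitions, notation and a review of tilting characters

### 2.1. Preliminaries

Let $G_N$ be $GL_N(\mathbb F)$ in case (S), and the quantum general linear group in case (H). A *weight* is a weakly decreasing $\mu\in\mathbb Z^N$. Its *beads* are the integers $\mu_i+N-i$. For $1\le a\le\ell$, *runner* $a$ consists of the integers $j\ell+\ell-a$, and $j$ is called the level. Thus runner $1$ is the rightmost runner of the abacus. The *content* of $\mu$ is $(c_1,\dots,c_\ell)$, where $c_a$ counts the beads on runner $a$.

Let $W=W_N$ be the ring of symmetric Laurent polynomials over $\mathbb Q$ in $x_1,\dots,x_N$. We write $\mathsf e_r,\mathsf h_r,\mathsf p_r$ for the elementary, complete and power sum functions, and $\det=x_1\cdots x_N$. Let $W^c$ be the span of the $s_\mu$ of content $c$, and let $\mathrm{pr}_c$ be the projection onto it.

The characters $t_\mu$ of the indecomposable tilting modules $T(\mu)$ form a basis of $W$. An element is *positive* if its coordinates in this basis are nonnegative, and $t_\mu$ *occurs* in it if the corresponding coordinate is nonzero. Simple modules are written $L(\mu)$. A bar denotes the same objects for the algebraic group $GL_m(\mathbb F)$. So $\bar t_\nu=t_\nu$ in case (S), and $\bar t_\nu=s_\nu$ in case (H).

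We use the following standard facts; see [D1], [D2], [BrK] and [LLT].

**(T1)** Weights of different contents lie in different blocks. We have $t_\mu\in s_\mu+\sum_{\lambda\lhd\mu}\mathbb Ns_\lambda$ and $t_{\mu+(1^N)}=\det\cdot t_\mu$. Tensor products and duals of tilting modules are tilting. The exterior powers are tilting, and each $T(\mu)$ is a summand of a tensor product of exterior powers and a power of $\det$.

**(T2)** Tilting modules restrict to tilting modules for Levi subgroups. If $\mu=(\alpha,\beta)$ and the variables are split accordingly as $(x,\tilde x)$, then the part of $t_\mu$ of top degree in $x$ is $t_\alpha(x)t_\beta(\tilde x)$.

**(T3)** Summing over partitions with at most $N$ parts,
$$\prod_{i,j}(1+x_iv_j)=\sum_\mu t_\mu(x)\operatorname{ch}L(\mu')(v).$$
The same holds with bars, and $\operatorname{ch}L(\ell\nu)(v)=\operatorname{ch}\bar L(\nu)(v_1^\ell,v_2^\ell,\dots)$.

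**(T4)** For regular $\mu$, the polynomial $P_\mu(x_1,\dots,x_N)$ equals $t_\mu$ if $len(\mu)\le N$, and is zero otherwise. Each $P_\mu$ is a polynomial in the $\mathsf p_r$ with $\ell\nmid r$. Finally, $P_\lambda P_\nu=\sum_\mu[\mathrm{Res}\,D^\mu:D^\lambda\boxtimes D^\nu]P_\mu$.

### 2.2. Cells

Write $\mu\preceq\nu$ if $t_\nu$ occurs in $gt_\mu$ for some positive $g$. The equivalence classes of this preorder are the *cells*, and they form a poset $\mathcal C_N$. Thick tensor ideals of tilting modules correspond to up-sets. The span of the $t_\mu$ in an up-set is an ideal of $W$ stable under every $\mathrm{pr}_c$.

Since $T$ is a summand of $T\otimes T^*\otimes T$,
$$t_\mu\text{ occurs in }t_\mu^2\,g\text{ for some positive }g. \tag{2.1}$$
So if $\lambda\succeq\mu,\nu$, then $\lambda$ lies above some constituent of $t_\mu t_\nu$. Hence the prime thick tensor ideals are the complements of the directed down-sets.

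**Lemma 2.2.1.** Let $g$ be the character of a tilting module $M$, and suppose $t_\nu$ occurs in $gt_\mu$. Then $t_\nu$ occurs in $gt_\lambda$ for some $\lambda$ which lies in the cell of $\nu$ and has the content of $\mu$.

*Proof.* Let $F$ be the functor $-\otimes M$, restricted to the blocks with the content of $\mu$. Its right adjoint $E$ tensors with the dual of $M$ and projects to those blocks. The counit $FEY\to Y$ splits for $Y=FT(\mu)$, and hence for its summand $Y=T(\nu)$. So $T(\nu)$ is a summand of $FT(\lambda)$ for some summand $T(\lambda)$ of $ET(\nu)$. ∎

### 2.3. Points where tilting characters are nonnegative

For $X=\{\mathbf k_1,\dots,\mathbf k_n\}$ and $a\in\mathbb R_{>0}^n$, put $x(X,a)=(a_1x(\mathbf k_1),\dots,a_nx(\mathbf k_n))$.

**Lemma 2.3.1.** We have $t_\mu(x(X,a))\ge0$ for all $\mu$. The set $\Psi_X=\{\mu:t_\mu(x(X,a))\neq0\}$ is independent of $a$, and is a directed down-set for $\preceq$.

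*Proof.* By (T2) and homogeneity, the inequality and the independence of $a$ both follow from the inequality for a single word with $a=1$.

In case (H) the value is the quantum dimension of a tilting module for $G_k$ with $k\le\ell$. By [AP] it vanishes unless $\mu_1-\mu_k\le\ell-k$. In that event $t_\mu=s_\mu$, and Weyl's formula gives a product of ratios of positive sines.

In case (S), tilting modules remain tilting along $GL_m\times GL_n\to GL_{mn}$, because exterior powers do [D1]. The same holds along the irreducible representation $SL_2\to GL_k$ for $k\le p$, where each exterior power is trivial or a summand of a tensor power. So it suffices to evaluate tilting characters of $SL_2$ at $e^{i\theta}$ with $\theta=\pi/p^r$.

Let $n=\sum_{j\le s}b_jp^j$ in base $p$, with $b_s\neq0$. Donkin's tensor product formula [D1] gives the value of the character of $T(n-1)$ as
$$\frac{\sin(b_sp^s\theta)}{\sin\theta}\prod_{j<s,\ b_j\ne0}2\cos(b_jp^j\theta).$$
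This is zero if $s\ge r$, and all its factors are positive if $s<r$.

Finally, if $t_\mu$ vanishes at the point, then so does every constituent of $gt_\mu$ for positive $g$. If $t_\mu$ and $t_\nu$ do not vanish, then some constituent of $t_\mu t_\nu$ does not. ∎

## 3. Evaluating tilting characters on strings

### 3.1. Motivation

If all the beads of a weight lie on one runner, the weight is a core with horizontal rim hooks added, as for the Carter partitions of [Be, Chapter 2]. Its tilting character is that of the core times a Frobenius twisted tilting character. We show that such a factorization holds for other contents after specializing the variables. For large $p$, a geometric relative of this result appears in [AH].

### 3.2. The evaluation map

Identify $W$ with $\bigwedge^N\mathbb Q[x^{\pm1}]$ by multiplying by the Vandermonde determinant $V$. Then $s_\mu$ is the wedge of the $x^b$, where $b$ runs over the beads of $\mu$ in decreasing order.

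Put $z=x^\ell$ and $u_a=x^{\ell-a}$. The $u_a$ form a basis of $\mathbb Q[x^{\pm1}]$ over $\mathbb Q[z^{\pm1}]$, so $\mathfrak g=\mathfrak{gl}_\ell(\mathbb Q[z^{\pm1}])$ acts on $W$. We write $E_{ab}$ for the matrix units and $\delta_a$ for the unit vectors of $\mathbb Z^\ell$. Multiplication by $\mathsf p_r$ is the action of $x^r\in\mathfrak g$. For $a\ne b$, the operator $z^rE_{ab}$ is the component of $x^{r\ell+b-a}$ which changes the content by $\delta_a-\delta_b$. It therefore preserves the span of every up-set.

Fix a partition $c$ of $N$ with at most $\ell$ parts, and put $m_k=c_k-c_{k+1}$. Let $n_1\le\dots\le n_s$ be the column lengths of $c$, so that $k$ appears $m_k$ times. With $\xi=e^{\pi i/\ell}$ and new variables $w_j$, put
$$\mathrm{res}_c(g)=g\big(w_1\Sigma_{n_1}(\xi),\dots,w_s\Sigma_{n_s}(\xi)\big).$$
Put $y_j=w_j^\ell$ and $z_j=(-1)^{n_j-1}y_j$. Every entry of $w_j\Sigma_{n_j}(\xi)$ has $\ell$th power $z_j$. Let $Y_k=\{y_j:n_j=k\}$, and let $A_c$ be the ring of Laurent polynomials over $\mathbb Q$ in the $y_j$ which are symmetric in each $Y_k$.

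Let $\kappa$ be the $\ell$-core with beads at levels $0,\dots,c_a-1$ of each runner $a$. Then $t_\kappa=s_\kappa$. The space $W^c\cong\bigotimes_a\bigwedge^{c_a}\mathbb Q[z^{\pm1}]$ is free on $s_\kappa$ over $R_c=\bigotimes_aW_{c_a}(Z_a)$, where $Z_a$ is a set of $c_a$ variables.

Define $\pi:R_c\to A_c$ by substituting $\{z_j:n_j\ge a\}$ for $Z_a$. Define $\pi$ on $W^c$ by $\pi(fs_\kappa)=\pi(f)$.

Call an operator on $W^c$ *admissible* if it is a composite of multiplications by positive elements and projections to contents. It sends $t_\mu$ to a nonnegative combination of the $t_\lambda$ with $\lambda\succeq\mu$.

**Proposition 3.2.1.** Let $h\in W^c$.

1. If the decreasing rearrangement of a content $b$ is not dominated by $c$, then $\mathrm{res}_c(W^b)=0$.
2. We have $\mathrm{res}_c(Vh)=\pm\,\pi(h)\prod_{i<j}(z_i-z_j)^{n_i}\prod_j\omega_j$. Here $\omega_j$ is a nonzero monomial in $w_j$ determined by $n_j$, and the sign is independent of $h$.
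3. For $g\in W$ we have $\pi(\mathrm{pr}_c(gh))=\hat g\,\pi(h)$, where $\hat g=\pi(\mathrm{pr}_c(gs_\kappa))$.
4. If $f$ is $\mathsf e_r(Y_k)$ or $\mathsf e_r(Y_k^{-1})$, there is an admissible operator $O$ with $\pi\circ O=f\pi$.
5. The map $\pi:W^c\to A_c$ is onto, with kernel
$$K=\sum_{a<\ell,\ r\in\mathbb Z}z^rE_{a+1,a}\,W^{c+\delta_a-\delta_{a+1}}.$$

The operators in (4) are modelled on the Gelfand–Graev words of [KM]. Part (5) is a form of the description of highest weight spaces of Weyl modules in [CP].

*Proof.* Let $\mathcal E=\bigotimes_j\bigwedge^{n_j}\mathbb Q[z_j^{\pm1}]^\ell$, with the $j$th exterior power taken over $\mathbb Q[z_j^{\pm1}]$. Comultiplication in the exterior algebra, followed by the natural quotient maps, gives a $\mathfrak g$-linear map $\mathrm{ev}:W\to\mathcal E$. By Laplace expansion, $\mathrm{res}_c(Vg)$ is obtained from $\mathrm{ev}(g)$ by evaluating the $j$th factor as a determinant at the points $w_j\Sigma_{n_j}(\xi)$.

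The contents in $\mathcal E$ are sums of $0$–$1$ vectors with $n_1,\dots,n_s$ ones. This proves (1). It also shows that the part of $\mathcal E$ of content $c$ is free of rank one over $\mathbb Q[z_1^{\pm1},\dots,z_s^{\pm1}]$, on $\Omega=\bigotimes_ju_1\wedge\dots\wedge u_{n_j}$.

In $\mathrm{ev}(s_\kappa)$ the beads of runner $a$ go one each to the factors with $n_j\ge a$, which gives a Vandermonde determinant in those $z_j$. Hence $\mathrm{ev}(s_\kappa)=\pm\prod_{i<j}(z_i-z_j)^{n_i}\,\Omega$. The generator $\mathsf p_r(Z_a)$ of $R_c$ acts as $z^rE_{aa}$, which multiplies $\Omega$ by $\pi(\mathsf p_r(Z_a))$. This proves (2).

Multiplication by $g$ is the action of an element of $U(\mathfrak g)$, and such an element acts on $\mathcal E$ linearly over the $z_j$. Its content-preserving part therefore multiplies the line through $\Omega$ by a Laurent polynomial. Taking $h=s_\kappa$ identifies this polynomial and proves (3).

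For (4), first let $k<\ell$. The components of $x$ are $\phi_1=zE_{\ell1}$ and $\phi_a=E_{a-1,a}$ for $a>1$. Apply the divided powers $\phi_a^r/r!$ in the order
$$a=1,2,\dots,k,\ \ell,\ell-1,\dots,k+1 .$$
On $\mathcal E$, each divided power applies $\phi_a$ to $r$ distinct factors in all possible ways. Starting from $\Omega$ we must end at a multiple of $\Omega$, so each factor receives all the $\phi_a$ or none of them. A factor receiving all of them ends with $u_k$ and without $u_{k+1}$, so it has $n_j=k$. It is then multiplied by $(-1)^{k-1}z_j=y_j$. The total multiplier is $\mathsf e_r(Y_k)$. The components of $x^{-1}$, applied in the reverse order, give $\mathsf e_r(Y_k^{-1})$.

For $k=\ell$, multiplication by $\sum_r\mathsf e_rv^r$ is induced by the matrix $1+vx$. Its principal minor on $u_1,\dots,u_n$ is $1$ for $n<\ell$, and is $1+(-1)^{\ell-1}zv^\ell$ for $n=\ell$. So $\widehat{\mathsf e_{\ell r}}=\mathsf e_r(Y_\ell)$, and likewise with inverted variables.

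For (5), we have $K\subseteq\ker\pi$ because $\mathrm{ev}$ kills $W^{c+\delta_a-\delta_{a+1}}$. Also $K$ is an $R_c$-submodule, since $[z^nE_{bb},z^rE_{a+1,a}]$ is a multiple of $z^{n+r}E_{a+1,a}$.

Put $\Pi_a(v)=\prod_{\zeta\in Z_a}(1-v\zeta)$ and $\Pi_{\ell+1}=1$. If $c_{a+1}>0$, apply $z^rE_{a+1,a}$ with $r\ge0$ to the abacus of content $c+\delta_a-\delta_{a+1}$ whose runners are filled consecutively from level $0$. The result is
$$\pm\sum_{j=0}^{c_a}(-1)^j\,\mathsf e_{c_a-j}(Z_a)\,\mathsf h_{j+r+1-c_{a+1}}(Z_{a+1})\,s_\kappa .$$
Up to sign, the sum is the coefficient of $v^{m_a+r+1}$ in $\Pi_a/\Pi_{a+1}$. So modulo $K$ each $\Pi_a/\Pi_{a+1}$ is a polynomial $Q_a$ of degree at most $m_a$. This is also true, trivially, when $c_{a+1}=0$.

Now $\Pi_a=Q_a\cdots Q_\ell$. Hence $R_c/K$ is generated by the coefficients of the $Q_a$ and the inverses of their top coefficients. Up to sign, $\pi$ sends these to the free generators $\mathsf e_r(Y_a)$ of $A_c$ and to the $\det(Y_a)^{-1}$. So $R_c/K\cong A_c$. ∎

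**Definition 3.2.2.** A weight is *extremal* if its content $c$ is a partition and $\pi(t_\mu)\ne0$. Let $B_c$ be the family of the $\pi(t_\mu)$ with $\mu$ extremal of content $c$.

**Lemma 3.2.3.** The family $B_c$ is a basis of $A_c$, and it is permuted by multiplication by each $\det(Y_k)$. Its elements are nonnegative for positive $y_j$, and are homogeneous in each $Y_k$.

*Proof.* Apply Lemma 2.3.1 to the words with first entry $n_j$ and all further entries $1$. It shows that the weights with $\mathrm{res}_c(t_\mu)=0$ form an up-set. By Proposition 3.2.1(1), the span of this up-set contains $K$. So $K$ is spanned by the $t_\mu$ it contains, and $B_c$ is a basis.

The same lemma shows that $\pi(t_\mu)=\mathrm{res}_c(t_\mu)/\mathrm{res}_c(t_\kappa)$ is nonnegative for positive $y_j$.

The series $\Pi_a/\Pi_{a+1}$ have integral coefficients, so $B_c$ is a $\mathbb Z$-basis of the integral elements of $A_c$. By Proposition 3.2.1(4), multiplication by $\mathsf e_r(Y_k)$ or $\det(Y_k)^{-1}$ has a nonnegative matrix in this basis. Thus $\det(Y_k)$ and its inverse both have nonnegative integer matrices, and so they permute $B_c$.

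The products $f$ of elements $\mathsf e_r(Y_k)$ and $\det(Y_k)^{-1}$ span $A_c$. Since $1\in B_c$, each $f$ is a sum of elements of $B_c$, and each $b\in B_c$ is a term in some $f$. Then $0\le b\le f$ for positive $y_j$. Rescaling $Y_k$ towards $0$ and $\infty$ shows that $b$ is homogeneous in $Y_k$. ∎

### 3.3. Building standard weights from cores

List the integers on runners $1,\dots,k$ in increasing order, indexed by $\mathbb Z$ so that $\ell-k$ has index $0$. The *$k$-string at position $d$* consists of those with indices $d,\dots,d+k-1$.

**Definition 3.3.1.** A *parameter* is a tuple $\boldsymbol\nu=(\nu^1,\dots,\nu^\ell)$, where $\nu^k$ is a weight for $GL_{m_k}$. Write its concatenation as $(\nu_1,\dots,\nu_s)$, and take the $n_j$-string at position $\nu_j+n_j(s-j)$ for each $j$. If every member of each string exceeds every member of the next, their union is the set of beads of a weight $\mu(c,\boldsymbol\nu)$. We call such weights *standard*.

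The condition is automatic for strings of equal length. It can always be met by adding suitable constants to $\nu^1,\dots,\nu^{\ell-1}$.

**Example 3.3.2.** We have $\mu(c,0)=\kappa$. For $\ell=3$, $c=(2,2)$ and $\nu^2=(2,0)$, the strings are $\{7,8\}$ and $\{1,2\}$, and the standard weight is $(5,5,1,1)$.

We need one family of decomposition numbers in Rouquier blocks. In case (H) these are due to Leclerc–Miyachi [LM] and Chuang–Tan [CT]. In case (S) they are due to Turner [Tu, Chapter VII].

**Theorem 3.3.3.** Suppose $m_a\ge2d$ for all $a$. Let $k<\ell$ and $\nu\vdash d$. Let $\kappa(\beta,\gamma)$ be the partition with core $\kappa$ whose quotient is $\beta$ on runner $k$, is $\gamma$ on runner $k+1$, and is empty elsewhere. Then
$$P_{\kappa(\nu,\emptyset)}=\sum_{\beta,\gamma}\langle\bar t_\nu,s_\beta s_{\gamma'}\rangle\,s_{\kappa(\beta,\gamma)},$$
where $\bar t_\nu$ is taken in at least $d$ variables.

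We now come to the main result of this section.

**Theorem 3.3.4.** The basis $B_c$ consists of the products $\prod_k\bar t_{\nu^k}(Y_k)$. If $\mu=\mu(c,\boldsymbol\nu)$ is standard, then $\pi(t_\mu)=\prod_k\bar t_{\nu^k}(Y_k)$.

*Proof.* **Step 1: leading terms.** Suppose first that $\mu$ is a single string at position $d$. Its beads differ by less than $\ell$, so no weight $\lambda\lhd\mu$ has the same content. Hence $t_\mu=s_\mu$ and $\pi(t_\mu)=y_1^d$.

Now split a standard $\mu$ into the weight $\alpha$ formed by its first $r$ strings and the weight $\beta$ formed by the rest. By (T2), the part of $Vt_\mu$ of top degree in the variables of $\alpha$ is $(Vt_\alpha)(Vt_\beta)$.

Apply Proposition 3.2.1(2) to $\mu$, $\alpha$ and $\beta$. If $\pi(t_\alpha)\pi(t_\beta)\ne0$, then the part of $\pi(t_\mu)$ of top degree in $y_1,\dots,y_r$ is
$$\pi(t_\alpha)\,\pi(t_\beta)\prod_{j\le r}y_j^{-n_j(s-r)}. \tag{3.1}$$
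The sign is fixed by nonnegativity. By induction, every standard $\mu$ is extremal, and $\pi(t_\mu)$ has lexicographic leading monomial $y^{\boldsymbol\nu}$.

**Step 2: strings of one length.** Let $c=(m^k)$. Every weight $\nu$ for $GL_m$ gives a standard weight, and hence an element $b^k_\nu\in B_c$ with leading monomial $y^\nu$. Only finitely many weights of the same degree are lexicographically smaller than $\nu$. So the $b^k_\nu$ form a basis and exhaust $B_c$. By Lemma 3.2.3, $b^k_{\nu+(1^m)}=\det\cdot\,b^k_\nu$.

**Step 3: arbitrary $c$.** Apply (3.1) at each place where the string length changes. Since $\pi(t_\mu)$ is homogeneous in each $Y_k$, it equals its top part. Thus $\pi(t_\mu)=\prod_kb^k_{\nu^k}(Y_k)$ for standard $\mu$.

Multiplying by determinants shows that all such products lie in $B_c$. They form a basis, so they exhaust it.

**Step 4: $b^k_\nu=\bar t_\nu$.** We may assume that $\nu$ is a partition, say of $d$. By (3.1) and (T2), we may also increase the number of variables.

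Let $k<\ell$, and take all the $m_a$ large. In the situation of Theorem 3.3.3, a bead moving one level down runner $a$ passes exactly $a-1$ beads. So
$$s_{\kappa(\beta,\gamma)}=(-1)^{(k-1)|\beta|+k|\gamma|}\,s_\beta(Z_k)\,s_\gamma(Z_{k+1})\,s_\kappa .$$
In plethystic notation, Theorem 3.3.3 therefore says that $t_{\kappa(\nu,\emptyset)}=(-1)^{(k-1)d}\,\bar t_\nu[Z_k-Z_{k+1}]\,s_\kappa$. Its image under $\pi$ is $\bar t_\nu(Y_k)$, which therefore lies in $B_c$. Step 3 and a comparison of leading monomials give $b^k_\nu=\bar t_\nu$.

Let $k=\ell$ and $c=(m^\ell)$, so that $s_\kappa=1$. The map $\mathrm{res}_c$ sends $\prod(1+x_iv_j)$ to $\prod(1+y_iv_j^\ell)$. Expanding both by (T3) gives $\pi(t_\mu)=\bar t_\nu$ when $\mu'=\ell\nu'$. This $\mu$ is $\mu(c,\nu)$. ∎

So the extremal weights of content $c$ are in bijection with the parameters $\boldsymbol\nu$.

## 4. Classifying cells

### 4.1. The recursion

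**Lemma 4.1.1.** Every cell contains an extremal weight. If $\mu\preceq\nu$ are extremal of contents $b$ and $c$, then $b\trianglelefteq c$.

*Proof.* Choose $\mu$ in the cell with lexicographically largest content $c$. The cell indexes a basis of a subquotient of $W$ on which $\mathfrak{sl}_\ell$ acts with nilpotent root vectors. Its set of contents is therefore invariant under permutations, and $c$ is a partition.

If $\pi(t_\mu)=0$, then Proposition 3.2.1(5) shows that $\mu$ lies above a weight of some content $c+\delta_a-\delta_{a+1}$. By Lemma 2.2.1 the cell contains a weight of that content. This contradicts the choice of $c$.

For the second claim, $\mathrm{res}_c(t_\nu)\ne0$ implies $\mathrm{res}_c(t_\mu)\neq0$ by Lemma 2.3.1. Now apply Proposition 3.2.1(1). ∎

The extremal weights in a cell thus share a content, which we call its *type*.

**Theorem 4.1.2.** Type is an order-preserving map from $\mathcal C_N$ onto the partitions of $N$ with at most $\ell$ parts, ordered by dominance. Taking parameters identifies the fibre over $c$ with the poset $\prod_{k=1}^\ell\bar{\mathcal C}_{m_k}$.

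*Proof.* Let $\mu$ and $\lambda$ be extremal of content $c$, with parameters $\boldsymbol\nu$ and $\boldsymbol\sigma$. It remains to show that $\mu\preceq\lambda$ if and only if $\nu^k\preceq\sigma^k$ for all $k$.

If $t_\lambda$ occurs in $gt_\mu$ with $g$ positive, then $\prod\bar t_{\sigma^k}$ occurs in $\hat g\prod\bar t_{\nu^k}$ by Proposition 3.2.1(3). By Theorem 3.3.4, $\hat g$ is a nonnegative combination of products of tilting characters. So $\nu^k\preceq\sigma^k$ for all $k$.

Conversely, suppose $\nu^k\preceq\sigma^k$ for all $k$. By (T1), $\prod\bar t_{\sigma^k}$ occurs in $f\prod\bar t_{\nu^k}$, where $f$ is a product of elements $\mathsf e_r(Y_k^{\pm1})$. By Proposition 3.2.1(4), $t_\lambda$ occurs in $Ot_\mu$ for an admissible operator $O$. ∎

Adding a constant to a weight does not change its cell. Hence every cell contains a standard weight.

### 4.2. Labels and prime ideals

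In case (H) each $\bar{\mathcal C}_m$ is a point. In case (S) the fibre over $(N)$ is a copy of $\mathcal C_N$, which gives an order embedding $\iota:\mathcal C_N\to\mathcal C_N$. The *depth* of a cell is the supremum of the $r$ for which it lies in $\iota^r(\mathcal C_N)$. We write $0$ for the least cell, that of the trivial module.

**Lemma 4.2.1.** In case (S) with $N\ge2$, every cell lies below some $\iota^r(0)$ and has finite depth.

*Proof.* For $c=(N)$ and $g=\sum_\gamma g_\gamma x^\gamma$ we have $\hat g=\sum_\gamma g_{p\gamma}y^\gamma$. If $g$ is positive, so is $\hat g$. If moreover $t_\nu$ occurs in $\hat g$, then $t_{\mu(c,\nu)}$ occurs in $gs_\kappa$, so $\iota(\nu)$ lies above a constituent of $g$.

Start with $g=\operatorname{ch}(T(\mu)\otimes T(\mu)^*)$, which has nonzero constant term. For large $r$, applying $g\mapsto\hat g$ a total of $r$ times gives a positive constant. Hence $\iota^r(0)\succeq\mu$.

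If $\mu$ had infinite depth, then $\iota^{r+1}(0)\preceq\mu\preceq\iota^r(0)$, so $0$ would have type $(N)$. But $\mathrm{res}_c(1)\neq0$ for every $c$, so the type of $0$ is dominated by $(N-1,1)$. ∎

A preorder is a *well-quasi-order* if every infinite sequence has a term lying below a later term. Equivalently, every infinite sequence has an infinite weakly increasing subsequence. Finite products of well-quasi-orders are well-quasi-orders.

**Theorem 4.2.2.** The poset $\mathcal C_N$ is well-quasi-ordered. The map $X\mapsto\Psi_X$ is a bijection from the labels of rank $N$ to the directed down-sets of $\mathcal C_N$. So these labels classify the prime thick tensor ideals of tilting modules for $G_N$.

*Proof.* A directed down-set $\Psi$ has a greatest type $c$, and its cells of type $c$ are cofinal in it. They form a directed down-set of $\prod_k\bar{\mathcal C}_{m_k}$, which is a product $\prod_k\Psi_k$ of directed down-sets. Conversely, each such product generates a directed down-set of $\mathcal C_N$. So $\Psi\mapsto(c;\Psi_1,\dots,\Psi_\ell)$ is a bijection.

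We compute these data for $\Psi_X$. In case (H), let $m_k$ be the multiplicity of the word $(k)$ in $X$. In case (S), let $X_k$ be the label obtained from the words beginning with $k$ by deleting that entry, and let $m_k$ be its rank. These numbers determine $c$.

Take $a$ with distinct entries. Evaluation at $x(X,a)$ is a specialization of $\mathrm{res}_c$. In case (H) the $y_j$ become positive numbers, and in case (S) the set $Y_k$ becomes $x(X_k,a^p)$. The $z_j$ are distinct: different words give different absolute values, and within one word we use the uniqueness of base $p$ expansions.

By Proposition 3.2.1 and Theorem 3.3.4, $\Psi_X$ has greatest type $c$, and in case (S) it has $\Psi_k=\Psi_{X_k}$. This finishes case (H), where $\mathcal C_N$ is finite.

In case (S) we use induction on $N$, the case $N\le1$ being trivial. If $c\ne(N)$, then every $m_k<N$ and induction applies. If $c=(N)$, replace $X$ by $X_1$ and $\Psi$ by $\Psi_1$, and repeat. This matches the labels and the down-sets for which the repetition stops.

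It fails to stop for exactly one label, namely $N$ copies of $(1,1,\dots)$. A down-set for which it fails to stop contains every $\iota^r(0)$, so it is all of $\mathcal C_N$ by Lemma 4.2.1. This proves the bijection.

Finally, take an infinite sequence of cells. If the depths are unbounded, the first term lies below a later one by Lemma 4.2.1. Otherwise pass to a subsequence of constant depth $r$, apply $\iota^{-r}$, and pass to a subsequence of constant type $c\ne(N)$. The fibre over $c$ is well-quasi-ordered by induction. ∎

## 5. Reading the label from the crystal

### 5.1. Crystal operators on weights

The set $\{\lambda:\lambda\preceq\mu\}$ equals $\Psi_{X(\mu)}$ for a unique label $X(\mu)$. We now compute this label without knowing any tilting characters. This section is not needed for Section 6.

Define $\tilde e_i,\tilde f_i,\varepsilon_i,\varphi_i$ on weights by the signature rule of [Be, Chapter 1], using rows $1,\dots,N$ extended infinitely to the left. Let $f_i,e_i\in\mathfrak g$ be the operators which add and remove $i$-boxes. We use the following known fact.

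**(T5)** If $r=\varepsilon_i(\mu)$, then $t_\mu$ occurs in no $f_i^{r+1}t_\lambda$, and it occurs in $f_i^rt_\lambda$ exactly when $\lambda=\tilde e_i^r\mu$.

After a shift by $\det$, (T3) turns this into the usual crystal property of $i$-restriction for the modules $L(\mu')$. See [BrK] and [CR, Proposition 5.20] in case (S). In case (H) the $t_\mu$ form a canonical basis [VV], and it is the corresponding property of that basis.

### 5.2. Every component contains a standard weight

**Theorem 5.2.1.** Each connected component of this crystal lies in one cell and contains a standard weight.

*Proof.* Let $r=\varepsilon_i(\mu)$. The operator $f_i^r$ is the component of $\mathsf p_1^r$ from the content of $\tilde e_i^r\mu$ to that of $\mu$. By Lemma 2.2.1 and the uniqueness in (T5), $\mu$ and $\tilde e_i^r\mu$ lie in the same cell. This proves the first claim.

For the second we use Kashiwara's method of extremal vectors [Ka]. Let $\mathcal M$ be the set of weights in the component whose content has maximal norm $\sum c_a^2$. The norm is strictly convex and symmetric along each $i$-string of the crystal. So each $\mu\in\mathcal M$ is an end of its $i$-string, and the other end is also in $\mathcal M$.

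Let $t_\mu^*$ be the coordinate functionals on $W$. Let $\mu$ and $\tilde e_i^r\mu$ be the two ends of an $i$-string. Then $t_\mu^*$ has $\mathfrak{sl}_2$-weight $-r$, and $t^*_\mu f_i^{r+1}=0$ by (T5). So it is an extreme vector of an irreducible $\mathfrak{sl}_2$-module of dimension $r+1$. By (T5) again, the other extreme vector is $t^*_{\tilde e_i^r\mu}$.

This has two consequences. First, the group $\Gamma$ generated by the elements $\exp(e_i)\exp(-f_i)\exp(e_i)$ permutes the lines $\mathbb Qt_\mu^*$ with $\mu\in\mathcal M$. Second, these functionals vanish on $e_iW^b$ and $f_iW^b$ whenever $b$ has larger norm than the contents in $\mathcal M$.

The group $\Gamma$ maps onto the affine symmetric group. So every $z^rE_{ab}$ with $a\ne b$ is $\Gamma$-conjugate to some $\pm e_i$, and the same vanishing holds for it. Also, some $\mu\in\mathcal M$ has a partition $c$ as its content. Then $t_\mu^*$ vanishes on the kernel $K$ of Proposition 3.2.1(5), so $\mu$ is extremal.

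Finally, $\Gamma$ contains a matrix $\mathrm{diag}(\pm z^{d_1},\dots,\pm z^{d_\ell})$ whenever $\sum d_a=0$. It acts on $A_c$ as $\pm\prod_k\det(Y_k)^{d_1+\dots+d_k}$. So within $\mathcal M$ we can add arbitrary constants to $\nu^1,\dots,\nu^{\ell-1}$, and so reach a standard weight. ∎

To find $X(\mu)$, move along the crystal to a standard weight $\mu(c,\boldsymbol\nu)$. In case (H), $X(\mu)$ is the multiset of its string lengths. In case (S), prefix $k$ to each word of $X(\nu^k)$, and take the union over $k$. A weight for $GL_1$ has the single word $(1,1,\dots)$. The procedure terminates by Lemma 4.2.1.

**Example 5.2.2.** Let $p=3$. The weight $(5,5,1,1)$ has two $2$-strings and parameter $(2,0)$. Four arrows lead from $(2,0)$ to $(4,2)$, which has two $1$-strings and parameter $(0,0)$. Two arrows lead from $(0,0)$ to $(1,1)$, which is a single $2$-string. So $X(5,5,1,1)=\{(2,1,2,1,1,\dots)\}$.

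## 6. Inductive systems

### 6.1. Four lemmas on branching

By (T4), $\lambda\le\mu$ if and only if $P_\mu$ occurs in $P_\lambda\mathsf p_1^{|\mu|-|\lambda|}$. This can be tested in any number of variables that is at least $len(\mu)$. In case (S), the first lemma is essentially [BaK, Proposition 5.2].

**Lemma 6.1.1.** If $\lambda$ and $\mu$ are regular and $len(\mu)>(\ell-1)|\lambda|$, then $\lambda\le\mu$.

*Proof.* Put $d=|\lambda|$. Let the successive ladders of $\mu$ have residues $i_1,\dots,i_n$ and contain $a_1,\dots,a_n$ boxes. By regularity, the ladder through the bottom box of the first column contains at least $d$ boxes.

Let $f_i$ denote $i$-induction on symmetric functions. By the ladder construction [LLT], $P_\mu$ occurs in $f_{i_n}^{a_n}\cdots f_{i_1}^{a_1}1$.

Boxes of equal residue are never adjacent. So if $Q$ is a projective character in one block, the component of $QP_\lambda$ with $d$ more $i$-boxes is a positive multiple of $f_i^dQ$. Hence $P_\mu$ occurs in $P_\lambda\mathsf p_1^{|\mu|-d}$. ∎

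Put $\tau_N(\mu)=\sum_{i>N}\mu_i$.

**Lemma 6.1.2.** If $\lambda\le\mu$, then $\tau_N(\lambda)\le\tau_N(\mu)$. Suppose that $\lambda=(\alpha,\nu)$ and $\mu=(\beta,\sigma)$ are regular partitions cut after row $N$, with $|\nu|=|\sigma|$. Then $\lambda\le\mu$ if and only if $\nu=\sigma$ and $\alpha\le\beta$.

*Proof.* Take parts of top degree in $x_1,\dots,x_N$ in the expansion of $t_\lambda\mathsf p_1^r$, and use (T2). ∎

Call a weight in $\mathbb Z^N$ *regular* if no $\ell$ of its entries are equal.

**Lemma 6.1.3.** The regular weights form an up-set for $\preceq$. It consists of the cells whose type has $c_\ell=0$.

*Proof.* We may assume $N\ge\ell$. Take $c=(N-\ell+1,1^{\ell-1})$. We claim that $\mu$ is regular exactly when $\mathrm{res}_c(t_\mu)=0$. Shifting by $\det$, assume $\mu_N\ge1$.

The $\mathsf p_r$ with $\ell\nmid r$ vanish on $w\Sigma_\ell(\xi)$. So for regular $\mu$, (T4) gives $\mathrm{res}_c(t_\mu)=P_\mu(w_1,\dots,w_{N-\ell})=0$.

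In general, (T3) gives
$$\sum_\mu\mathrm{res}_c(t_\mu)\operatorname{ch}L(\mu')=\sum_{\sigma,r}t_\sigma(w_1,\dots,w_{N-\ell})\,y_s^r\,\operatorname{ch}L(\sigma')\operatorname{ch}L\big(\ell\cdot(1^r)\big).$$
If $\mu$ has $\ell$ parts equal to $r$, delete them to obtain $\sigma$. The corresponding product contains $L(\mu')$. No cancellation can occur, so $\mathrm{res}_c(t_\mu)\neq0$.

The claim and Lemma 2.3.1 give the first statement. For the second, every cell contains a standard weight, and a standard weight is regular exactly when it has no $\ell$-string. ∎

The last lemma says that the cell order is the stable form of the branching order.

**Lemma 6.1.4.** Let $\alpha$ be a regular partition with exactly $N$ parts. There is an $M$ such that every weight $\beta\succeq\alpha$ with $\beta_N\ge M$ satisfies $\beta\ge\alpha$.

*Proof.* The $t_\beta$ with $\beta\succeq\alpha$ and $\beta_N\ge0$ span an ideal of the Noetherian ring $\mathbb Q[x_1,\dots,x_N]^{S_N}$. Choose finitely many generators $t_{\beta^j}$ from among them. By (2.1), there is a positive $g$ such that they all occur in $t_\alpha^2g$. Choose $M\geq 1$ so that $\det^{M-1}t_\alpha g$ is a polynomial.

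Suppose $\beta\succeq\alpha$ and $\beta_N\ge M$. Then $\det^{-M}t_\beta$ lies in the ideal, so it occurs in some $t_{\beta^j}t_\gamma$ with $\gamma$ a partition. Hence $t_\beta$ occurs in $t_\alpha h$, where $h=\det^Mt_\alpha g\,t_\gamma$.

Every $t_\sigma$ occurring in $h$ has $\sigma_N\ge1$ and $\sigma\succeq\alpha$. By Lemma 6.1.3, $\sigma$ is a regular partition, so $t_\sigma$ occurs in $\mathsf p_1^{|\sigma|}$. Therefore $t_\beta$ occurs in $t_\alpha\mathsf p_1^{|\beta|-|\alpha|}$. ∎

### 6.2. The classification

*Proof of Theorem 1.2.2(1) and (2).* We first show that $(X,\nu)\mapsto\Phi(X,\nu)$ is a bijection onto the proper directed inductive systems. By Theorem 4.2.2 and Lemma 6.1.3, the regular labels of rank $N$ index the directed down-sets of $\mathcal C_N$ which contain a regular weight. The regular weights are cofinal in such a down-set.

The set $\Psi_X$ is directed and stable under adding $(1^N)$. So Lemmas 6.1.2 and 6.1.4 show that $\Phi(X,\nu)$ is a directed inductive system.

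By Lemma 6.1.2 this system determines the pair. Indeed, $N$ is the least index for which $\tau_N$ is bounded on it. The members maximizing $\tau_N$ all have the form $(\alpha,\nu)$, and these $\alpha$ generate $\Psi_X$. In particular, the system is proper.

Conversely, let $\Phi$ be a proper directed inductive system. Its partitions have bounded length by Lemma 6.1.1. Let $N\ge1$ be least such that $\tau_N$ is bounded on $\Phi$, and let $d$ be its maximum.

The members with $\tau_N(\mu)=d$ and $\mu_N>d$ form a nonempty up-set of $\Phi$, because $\tau_{N-1}$ is increasing and unbounded. This up-set is cofinal and directed. By Lemma 6.1.2 its members have the form $(\beta,\nu)$ for a single $\nu$. The weights $\beta$ generate some $\Psi_X$ with $X$ regular, and so $\Phi\subseteq\Phi(X,\nu)$.

Given a generator $(\alpha,\nu)$ of $\Phi(X,\nu)$, directedness provides $(\beta,\nu)\in\Phi$ with $\beta\succeq\alpha$ and $\beta_N$ arbitrarily large. By Lemmas 6.1.4 and 6.1.2, $(\alpha,\nu)\in\Phi$. So $\Phi=\Phi(X,\nu)$.

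Next we show that $\le$ is a well-quasi-order. Take an infinite sequence of regular partitions. If the lengths are unbounded, use Lemma 6.1.1. Otherwise pass to a subsequence in which the first $N$ parts tend to infinity and the others are constant. If $N=0$ we are done. If $N>0$, Theorem 4.2.2 lets us assume that the first $N$ parts form a $\preceq$-increasing sequence of weights. Lemmas 6.1.4 and 6.1.2 then give a term below a later term.

It follows that descending chains of down-sets terminate. A nonempty down-set which is not directed is a union of two smaller down-sets. So every down-set is a finite union of directed ones.

For an inductive system the finite pieces can be discarded, because each element begins an infinite chain, and that chain lies in one piece. A directed down-set contained in a finite union of down-sets lies in one of them. Hence the indecomposable systems are exactly the directed ones, and the irredundant decomposition is unique. ∎

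### 6.3. Primitive ideals

The link between ideals and inductive systems is due to Zalesskii [Za]. We include the argument for primitive ideals.

*Proof of Theorem 1.2.2(3).* Let $\epsilon_\lambda\in H_{|\lambda|}$ be a primitive idempotent for $D^\lambda$. For $|\lambda|\le|\mu|$, we have $\lambda\le\mu$ exactly when $\epsilon_\mu\in H_{|\mu|}\epsilon_\lambda H_{|\mu|}$. So for a simple $H_\infty$-module $M$, the set $\Phi(M)=\{\lambda:\epsilon_\lambda M\ne0\}$ is an inductive system.

Suppose $av\ne0$, with $a\in H_\infty$ and $v\in M$. Choose $b$ with $bav=v$, and $n$ with $a,b\in H_n$. Some polynomial in $ba$ without constant term is an idempotent fixing $v$. Hence $H_naH_n$ contains $\epsilon_\mu$ for some $\mu\in\Phi(M)$ of size $n$.

Thus $aM\neq0$ if and only if the ideal generated by $a$ contains some $\epsilon_\mu$ with $\mu\in\Phi(M)$. So $\Phi(M)$ and $\operatorname{Ann}M$ determine each other, with inclusions reversed. Taking $a=\epsilon_\lambda h\epsilon_\nu$ for a suitable $h$ shows that $\Phi(M)$ is directed.

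Conversely, let $\Phi$ be directed, and choose a cofinal chain $\mu^1<\mu^2<\cdots$. Choose primitive idempotents $\epsilon_j$ for the $\mu^j$ with $\epsilon_j\epsilon_{j+1}=\epsilon_{j+1}\epsilon_j=\epsilon_{j+1}$. The left ideals $H_\infty(1-\epsilon_j)$ are proper and increasing. So some simple module $M$ contains a vector $v\ne0$ fixed by every $\epsilon_j$, and $\Phi\subseteq\Phi(M)$.

If $\lambda\in\Phi(M)$, then $a\epsilon_\lambda bv=v$ for some $a$ and $b$. For large $j$, the element $\epsilon_ja\epsilon_\lambda b\epsilon_j$ lies in the local algebra $\epsilon_jH_{|\mu^j|}\epsilon_j$ and fixes $v$, so it is a unit there. Hence $\lambda\le\mu^j$, and $\Phi(M)=\Phi$.

Finally, the system of all regular partitions is directed by Lemma 6.1.1. It gives the smallest primitive ideal. ∎

### 6.4. Coulembier's conjecture

*Proof of Theorem 1.2.3.* A proper T-indecomposable system is directed, so it equals some $\Phi(X,\nu)$. If $P_\mu$ occurs in $P_\lambda^2$, then $\mu\trianglelefteq2\lambda$, so $\tau_N(\mu)\ge2\tau_N(\lambda)$. As $\tau_N$ is bounded on the system, $\nu=\emptyset$.

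Conversely, let $X$ be regular of rank $N\geq1$. Every $P_\lambda$ is nonnegative at $x(X)$, and
$$\mathsf p_1(x(X))=\sum_{\mathbf k\in X}\prod_r\frac{\sin(k_r\pi/\ell^r)}{\sin(\pi/\ell^r)}>0 .$$
By (T4), $\{\lambda:P_\lambda(x(X))\ne0\}$ is a T-indecomposable inductive system. Its members with exactly $N$ parts form a nonempty up-set in it, so they are cofinal. Hence it equals $\Phi(X,\emptyset)$.

In case (S), the system of an object $Y$ of $\mathrm{Ver}_{p^\infty}$ is $\{\lambda:\epsilon_\lambda Y^{\otimes|\lambda|}\ne0\}$. By [BEO], there are symmetric monoidal functors $F_r$ from tilting modules for $SL_2$ to $\mathrm{Ver}_{p^r}$. The Frobenius–Perron dimension of $F_r(T)$ is the character of $T$ evaluated at $e^{\pi i/p^r}$. By [BEO, Theorem 1.3], the simple objects of $\mathrm{Ver}_{p^\infty}$ are, without repetition, the objects $L_{\mathbf k}=\bigotimes_rF_r(T(k_r-1))$ with $k_1<p$.

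Let $Y=\bigoplus_{\mathbf k\in X}L_{\mathbf k}$. It is the image of a tilting module for a product of copies of $SL_2$. So $\epsilon_\lambda Y^{\otimes|\lambda|}$ has Frobenius–Perron dimension $P_\lambda(x(X))$, and the system of $Y$ is $\Phi(X,\emptyset)$. Theorem 1.2.2(1) now gives the bijection. ∎

## 7. Conclusion

Three questions remain open here.

Theorem 4.1.2 compares cells of the same type, and Section 5 decides when two weights lie in the same cell. For cells of different types we have no combinatorial rule for the order. So we have not described all inclusions among the systems $\Phi(X,\nu)$.

We have not treated $H_n(q)$ with $q\ne1$ in positive characteristic. We expect the same answer, with words satisfying $k_1\le\ell$ and $k_r\le p$ for $r\ge2$.

Finally, inductive systems detect only the ideals of $H_\infty$ which are intersections of primitive ideals. Our methods do not describe the others.
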